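# Schur algebras of Weil groups and modular representations of general linear groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** The affine $q$-Schur algebra describes only a quotient of the $\ell$-modular unipotent block of a $p$-adic $\mathrm{GL}_n$. We attach an explicit algebra of operators to the Weil group and prove that it describes the whole category of smooth representations. This holds integrally, in every depth and for every $\ell\ne p$. An explicit quotient of this algebra is Morita equivalent to the sum of the unipotent blocks of $\mathrm{GL}_n(q)$. We deduce that these blocks, whatever their defect groups, depend up to Morita equivalence only on the closed subgroup of $\mathbb Z_\ell^\times$ generated by $q$.

## 1. Introduction

### 1.1. What was known

Let $F$ be a finite extension of $\mathbb Q_p$ with residue field $\mathbb F_q$, and let $\ell\neq p$ be a prime. The $q$-Schur algebra was introduced to study the $\ell$-modular representations of $\mathrm{GL}_n(q)$. The affine $q$-Schur algebra, presented by Doty and Green [DG], plays the same role for $\mathrm{GL}_n(F)$. In both cases the Schur algebra describes only a quotient of the unipotent blocks [DJ, BDK, V2, MS]. It sees their simple modules but not all extensions between them. This leaves two problems.

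*Describe the whole category.* Helm and Moss [HM] determined its centre. Dat [D3] described the depth-zero part in terms of the group algebras of finite general linear groups. For the derived category of the unipotent block, there is Berry's dg Schur algebra [Be] and, for large $\ell$, Zhu's embedding into coherent sheaves [Zh].

*Determine how the blocks depend on $q$.* The $\ell$-fusion system of $\mathrm{GL}_n(q)$ depends only on the closed subgroup $\overline{\langle q\rangle}\subset\mathbb Z_\ell^\times$ [BMO]. So does its mod $\ell$ cochain algebra; see [Ro, §6.1] and [Et, §1.3.3]. These invariants do not determine Morita classes of blocks, as $A_4$ and $A_5$ show for $\ell=2$. With abelian defect groups, derived equivalences follow from [CR], and Morita equivalences are known for particular families [Pu, Tu].

The strongest general result I know is due to Eteve [Et], who answered a question of Rouquier. For a reductive group with connected centre and a given $q$, there exists $n_q$ such that the unipotent categories over $\mathbb F_\ell$ for $q$ and $q'$ are equivalent whenever $v_\ell(q-q')\ge n_q$.

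We solve both problems for $\mathrm{GL}_n$. Other reductive groups are not treated.

### 1.2. Results

Let $k=\overline{\mathbb F}_\ell$. Let $\mathcal O$ be the ring of Witt vectors of $k$, with $\sqrt{-1}$ adjoined if $\ell=2$. It contains $\sqrt p$ and all $p$-power roots of unity. Let $\mathfrak l$ be its maximal ideal and $L$ an algebraic closure of its fraction field. A subscript $L$ denotes extension of scalars.

Let $\mathcal W_F$ be the Weil group, and $\nu$ the unramified character sending arithmetic Frobenius to $q$. Let $I'$ be the kernel of the $\ell$-adic tame character of inertia. Fix an open subgroup $J\subset I'$ that is normal in $\mathcal W_F$, and put $\Gamma=\mathcal W_F/J$.

For a composition $\lambda=(\lambda_1,\dots,\lambda_r)$ of $n$ with positive parts, we make four definitions.

* $\mathfrak X_\lambda$ is the set of tuples $(\rho_1,\dots,\rho_r)$ of isomorphism classes of smooth semisimple $L$-representations of $\Gamma$, with $\dim\rho_i=\lambda_i$.
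* $Z_\lambda$ is the $\mathcal O$-algebra of functions on $\mathfrak X_\lambda$ generated by the coefficients of the characteristic polynomials of the $\rho_i(\gamma)$, for $\gamma\in\Gamma$.
* $D_\lambda\subset\mathfrak X_\lambda$ is the locus where $\operatorname{Hom}_\Gamma(\rho_j\nu,\rho_i)\ne0$ for some $i\le j$.
* $I_\lambda\subset Z_\lambda$ is the ideal of functions vanishing on $D_\lambda$.

For $\lambda=(n)$ we write $\mathfrak X$, $Z$ and $D$. The direct sum map $\mathfrak X_\lambda\to\mathfrak X$ makes $Z_\lambda$ a $Z$-algebra. Put $\mathbf Z=\bigoplus_\lambda Z_\lambda$ and $\mathbf I=\bigoplus_\lambda I_\lambda$. The **Schur algebra of $\Gamma$** is
$$S=\{u\in\operatorname{End}_Z(\mathbf Z):u(\mathbf I)\subset\mathbf I\}.$$

Let $\operatorname{Rep}_n(\Gamma)$ be the direct factor of the category of smooth $\mathcal O[\mathrm{GL}_n(F)]$-modules whose irreducible $L$-representations have semisimple Langlands parameter in $\mathfrak X$. Every block lies in $\operatorname{Rep}_n(\Gamma)$ for small enough $J$.

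**Theorem A.** *There is a $Z$-linear equivalence between $\operatorname{Rep}_n(\Gamma)$ and the category of right $S$-modules.*

The proof identifies $S$ with the endomorphism algebra of a sum of parabolically induced Gelfand–Graev representations. By [CS], the factor of $S_L$ belonging to unramified parameters is therefore Morita equivalent to the affine $q$-Schur algebra $\widehat{\mathbf S}_q(N,n)_L$ of [DG], for $N\ge n$. Over $\mathcal O$, the algebra $S$ also records the congruences between unramified and ramified parameters.

Now take $J=I'$, so that $\operatorname{Rep}_n(\Gamma)$ is the unipotent block. Then $\Gamma=\tau^{\mathbb Z_\ell}\rtimes\varphi^{\mathbb Z}$, with $\varphi\tau\varphi^{-1}=\tau^q$.

For an orbit $o$ of $z\mapsto z^q$ on the $\ell$-power roots of unity in $L$, let $\rho_o$ be the representation with basis $(v_z)_{z\in o}$ and
$$\tau v_z=zv_z,\qquad\varphi v_{z^q}=v_z.$$
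Let $\mathcal P_n$ be the set of partition-valued functions $\mu$ on these orbits with $\sum_o|o|\,|\mu(o)|=n$. Writing $(i,j)$ for the box in row $i$ and column $j$, put
$$\rho_\mu=\bigoplus_o\ \bigoplus_{(i,j)\in\mu(o)}\rho_o\,\nu^{\,j-i},\qquad\Sigma_n=\{\rho_\mu:\mu\in\mathcal P_n\}.$$
Note that $\rho_\mu$ determines $\mu$.

Let $\mathfrak j_\lambda\subset Z_\lambda$ be the ideal of functions that vanish whenever $\rho_1\in\Sigma_{\lambda_1}$. Regard its elements as multiplication operators on the summand $Z_\lambda$ of $\mathbf Z$. Let $\overline S$ be the largest $\mathcal O$-torsion-free quotient of $S$ in which all the $\mathfrak j_\lambda$ vanish.

Finally, let $B_n(q)$ be the sum of the unipotent blocks of $\mathcal O\,\mathrm{GL}_n(q)$. Its irreducible characters are Green's characters $\chi_\mu$, for $\mu\in\mathcal P_n$ [BM]. We label them so that the trivial character corresponds to a single row.

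**Theorem B.** *The category of $B_n(q)$-modules is $\mathcal O$-linearly equivalent to that of right $\overline S$-modules. The character $\chi_\mu$ corresponds to the unique simple $\overline S_L$-module with central character $\rho_\mu$.*

**Theorem C.** *Let $q,q'$ be prime powers, prime to $\ell$, that generate the same closed subgroup of $\mathbb Z_\ell^\times$.*

1. *For every $n$, the algebras $B_n(q)$ and $B_n(q')$ are Morita equivalent over $\mathcal O$, by an equivalence sending $\chi_\mu$ to $\chi_\mu$.*
2. *Let $F,F'$ be local fields of characteristic zero with residue fields $\mathbb F_q,\mathbb F_{q'}$. Then the unipotent blocks of $\mathrm{GL}_n(F)$ and $\mathrm{GL}_n(F')$ have $\mathcal O$-linearly equivalent subcategories of $\ell$-power-torsion objects of finite length.*

*Conversely, if $B_n(q)$ and $B_n(q')$ are Morita equivalent for all $n$, then $\overline{\langle q\rangle}=\overline{\langle q'\rangle}$.*

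For odd $\ell$, the hypothesis says that $q$ and $q'$ have the same order $e$ modulo $\ell$ and that $v_\ell(q^e-1)=v_\ell(q'^e-1)$. For $\ell=2$, it says that $v_2(q\pm1)=v_2(q'\pm1)$ for both signs.

Thus $q$ and $q'$ need not be congruent modulo $\ell$. For example, the unipotent $5$-blocks of $\mathrm{GL}_n(2)$ and $\mathrm{GL}_n(3)$ are Morita equivalent for every $n$. The hypothesis also holds in the setting of the Glauberman correspondence, where $q'=q^a$ with $a$ prime to $|\mathrm{GL}_n(q)|$, and $\ell$ divides $|\mathrm{GL}_n(q)|$.

### 1.3. Method

We show that the Whittaker functor is faithful on projectives even modulo $\ell$. This reduces Theorem A to characteristic zero, where it can be checked in codimension one. The statement is modelled on Soergel's Struktursatz and on the residue description of Hecke algebras in [GKV].

Theorem B lifts the evaluation map from affine to finite Hecke algebras to the level of group algebras.

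Theorem C rests on the fact that the profinite completion of $\Gamma$ depends only on $\overline{\langle q\rangle}$. That completion can remove the dependence on a parameter is familiar from the work of Lusztig, Brundan–Kleshchev and Rouquier on Hecke algebras.

## 2. Results used

Let $G=G_n=\mathrm{GL}_n(F)$ and $M_\lambda=\prod G_{\lambda_i}$. Let $U$ be the upper unitriangular group and $\psi:U\to\mathcal O^\times$ a generic character. For a representation $V$ of $M_\lambda$, write $V_\psi$ for its $(U\cap M_\lambda,\psi)$-coinvariants.

Let $r_\lambda$ and $\bar r_\lambda$ be the normalised Jacquet functors for the upper and lower block triangular parabolics. Let $i_\lambda$ be normalised induction from the *lower* one, so that $\bar r_\lambda$ is left adjoint to $i_\lambda$. We denote a cuspidal $L$-representation and its parameter by the same letter.

**(K1) The centre.** The direct factors $\operatorname{Rep}_n(\Gamma)$ exist, and are compatible with unramified twists, parabolic induction and Jacquet functors [H1, HM]. The centre of $\operatorname{Rep}_n(\Gamma)$ is $Z$. It is of finite type over $\mathcal O$, and acts on an irreducible $L$-representation by evaluation at its parameter.

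In more detail, [HM] identifies the centre with the ring of invariant functions on the scheme of parameters. That ring is the excursion algebra, by [FS, Theorem VIII.3.6]. The excursion algebra is generated by coefficients of characteristic polynomials, by [Do].

The ring $Z_L$ is the coordinate ring of the Bernstein variety $\mathfrak X$. This is a finite disjoint union of products of symmetric powers of $\mathbb G_m$, so it is smooth. It follows that $Z_\lambda$ is the tensor product of the centres for the groups $G_{\lambda_i}$. It is finite over $Z$, because the eigenvalues of $\rho_i(\gamma)$ are among those of $\bigoplus_j\rho_j(\gamma)$.

**(K2) Gelfand–Graev representations** ([H2, §§3, 5]; see also [Ha, Appendix A]). Let $W_\lambda$ be the component belonging to $\Gamma$ of $\operatorname{c-Ind}_{U\cap M_\lambda}^{M_\lambda}\psi$, and let $W=W_{(n)}$. Then $W_\lambda$ is finitely generated, projective, and admissible over $\operatorname{End}(W_\lambda)=Z_\lambda$. On that component there is a natural isomorphism $\operatorname{Hom}(W_\lambda,V)\cong V_\psi$. The statements for $M_\lambda$ follow from those for $G_n$ by taking tensor products.

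If $V$ is irreducible over $k$ or $L$, then $\dim V_\psi\le1$, and $V$ is called *generic* when equality holds. Cuspidal representations are generic. Finitely generated admissible $k$-representations have finite length [V1].

**(K3) Second adjointness** [D2]. Over $\mathcal O$, the functor $i_\lambda$ is left adjoint to $r_\lambda$.

**(K4) Generic irreducibility** [D1, Theorem 5.1]. Let $\sigma$ be an irreducible $k$-representation of $M_\lambda$. Then $i_\lambda(\sigma\chi)$ is irreducible for all $\chi$ in a nonempty open subset of the torus of unramified $k$-characters.

**(K5) Products of cuspidals over $L$** [BZ, Ze]. A parabolic product of cuspidal representations has exactly one generic constituent. It is irreducible if its parameter is not in $D$.

For cuspidal $\alpha$, the product $\alpha\times\alpha\nu$ has length two. The only nonzero proper Jacquet module $r_\lambda$ of its non-generic constituent $\langle\alpha,\alpha\nu\rangle$ is $\alpha\boxtimes\alpha\nu$.

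Call $x\in D$ *general* if $x=\alpha\oplus\alpha\nu\oplus\beta_1\oplus\dots\oplus\beta_s$ is multiplicity free, and no other pair of its irreducible constituents differs by $\nu$. A general $x$ is the parameter of exactly two irreducible representations: a generic one $\pi_+$, and
$$\pi_-=\langle\alpha,\alpha\nu\rangle\times\beta_1\times\dots\times\beta_s.$$
Each occurs once in the full product.

**(K6) Hecke algebras** [BK]. Let $H_m(Q)$ be the affine Hecke algebra with generators $T_i$, $X_i^{\pm1}$, normalised by
$$(T_i-Q)(T_i+1)=0,\qquad T_iX_iT_i=QX_{i+1}.$$
It is free of finite rank over its centre, the ring of symmetric Laurent polynomials.

Consider the Bernstein block over $L$ given by inertially distinct cuspidals $\alpha_j$ with multiplicities $m_j$. It is equivalent to the category of modules over $\bigotimes_jH_{m_j}(Q_j)$, where each $Q_j>1$ is a power of $q$. The components of the functors $r_\lambda$ correspond to restriction to parabolic subalgebras. In particular, the generalised weights of the $X_i$ record the cuspidal constituents of Jacquet modules, with $\alpha_j\nu^c$ corresponding to the eigenvalue $Q_j^c$.

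## 3. The Whittaker functor modulo $\ell$

The first lemma is due to Bushnell and Henniart [BH1] over $\mathbb C$.

**Lemma 1.** $\bar r_\lambda W\cong W_\lambda$.

*Proof.* Let $M\bar N$ be the lower parabolic, with $M=M_\lambda$. Filter $\operatorname{c-Ind}_U^G\psi$ by the double cosets $UwM\bar N$, where $w$ is a permutation matrix.

For a $p$-power root of unity $\zeta\neq1$, the element $\zeta-1$ is a unit in $\mathcal O$. So the piece indexed by $w$ has zero $\bar N$-coinvariants unless $\psi$ is trivial on $U\cap w\bar Nw^{-1}$. In that case $w\bar Nw^{-1}$ contains no simple root subgroup. Hence $w^{-1}Uw$ lies in the upper parabolic, which forces $w\in M$.

The coinvariants of this remaining piece are an unramified twist of $\operatorname{c-Ind}_{U\cap M}^M\psi$. Multiplying functions by the twisting character removes the twist. Now take the components belonging to $\Gamma$. ∎

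Put $P_\lambda=i_\lambda W_\lambda$, $P=\bigoplus_\lambda P_\lambda$ and $E=\operatorname{End}_G(P)$.

**Lemma 2.** *$P$ is a finitely generated projective generator of $\operatorname{Rep}_n(\Gamma)$. Moreover $\operatorname{Hom}(W,P_\lambda)\cong Z_\lambda$, compatibly with the actions of $Z_\lambda$ and $Z$.*

*Proof.* By (K2) and (K3),
$$\operatorname{Hom}(P_\lambda,\pi)\cong(r_\lambda\pi)_\psi.\tag{1}$$
This functor is exact and commutes with direct sums, so $P$ is finitely generated and projective.

Every irreducible representation over $k$ or $L$ has a Jacquet module with a cuspidal, hence generic, constituent. It therefore receives a nonzero map from $P$. A simple object of the category is a representation over $k$ or over $\operatorname{Frac}\mathcal O$. In the second case we may extend scalars to $L$ and pass to an irreducible subquotient. So every simple object receives a nonzero map from $P$, and $P$ is a generator.

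By Lemma 1, $\operatorname{Hom}(W,P_\lambda)\cong\operatorname{End}(W_\lambda)$ is free of rank one over $Z_\lambda$. Hence $Z$ acts on it through a homomorphism $Z\to Z_\lambda$.

Let $\sigma$ be the generic irreducible representation of $M_\lambda$ with parameter $y\in\mathfrak X_\lambda$. A nonzero map $W_\lambda\to\sigma$ induces a map $Z_\lambda\to\operatorname{Hom}(W,i_\lambda\sigma)\cong L$, which is evaluation at $y$. On the target, $Z$ acts by evaluation at the direct sum of $y$. So $Z\to Z_\lambda$ is the direct sum map. ∎

The functor $\operatorname{Hom}(W,-)$ now gives a homomorphism of $Z$-algebras
$$\Phi:E\longrightarrow\operatorname{End}_Z(\mathbf Z),$$
whose image contains the multiplication operators of every $Z_\lambda$.

**Proposition 3.** *If $V\subset P_\lambda\otimes k$ is a nonzero subrepresentation, then $\operatorname{Hom}(W,V)\ne0$.*

*Proof.* Write $M=M_\lambda$, $i=i_\lambda$ and $\overline W=W_\lambda\otimes k$, so that $V\subset i\overline W$.

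*Step 1: a quotient of finite length.* The values $f(1)$, for $f\in V$, form a nonzero subrepresentation of $\overline W$. Elements of $\overline W$ are functions on $M$, and evaluation at the identity factors through $\overline W_\psi$. So there is $f\in V$ such that $h=f(1)$ has nonzero image in $\overline W_\psi\cong Z_\lambda\otimes k$.

By Krull's theorem, this image remains nonzero modulo $\mathfrak m^j$ for some maximal ideal $\mathfrak m$ and some $j$. The representation $\overline W/\mathfrak m^j\overline W$ has finite length by (K2). Let $\sigma$ be its quotient by the largest subrepresentation without generic constituents, and let $\eta:\overline W\to\sigma$ be the projection. Then $\eta(h)\ne0$, and every irreducible subrepresentation of $\sigma$ is generic.

*Step 2: twisting.* For an unramified $k$-character $\chi$ of $M$, define an $M$-map
$$\eta_\chi:\overline W\to\sigma\chi,\qquad h'\mapsto\eta(\chi^{-1}h'),$$
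where $\chi^{-1}h'$ is the pointwise product.

Extend $\eta$ by zero to the other components of $\operatorname{c-Ind}\psi$. Write $h$ as a finite sum $\sum h_a$, where each $h_a$ is supported in a single coset $m_a M^0$ of the common kernel $M^0$ of the unramified characters. Then
$$\eta_\chi(h)=\sum_a\chi(m_a)^{-1}\eta(h_a).$$
This is a regular function of $\chi$ that is nonzero at $\chi=1$. So, for $\chi$ in a nonempty open set, $i(\eta_\chi)$ maps $V$ onto a nonzero subrepresentation of $i(\sigma\chi)$.

*Step 3: the socle of $i(\sigma\chi)$.* By (K4), we may also assume that $i(\sigma'\chi)$ is irreducible for each of the finitely many constituents $\sigma'$ of $\sigma$.

By the geometric lemma, the kernel of $\bar r_\lambda i(\sigma'\chi)\to\sigma'\chi$ is filtered by pieces indexed by non-diagonal matrices $(a_{bc})$. These matrices have nonnegative integer entries, and their row and column sums are $\lambda$.

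Let $\varpi$ be a uniformiser of $F$. Write $\chi=\boxtimes_b(\chi_b\circ\det)$ and $u_b=\chi_b(\varpi)$. Consider the central element of $M$ equal to $\varpi$ in block $c$ and to $1$ elsewhere. There is a finite set $C\subset k^\times$, independent of $\chi$, such that the eigenvalues of this element lie

* in $C\prod_bu_b^{a_{bc}}$ on the piece indexed by $(a_{bc})$;
* in $Cu_c^{\lambda_c}$ on $\sigma\chi$.

For a non-diagonal matrix, these two monomials differ for some $c$. So, after shrinking the open set, no piece admits a nonzero map to $\sigma\chi$. This gives
$$\operatorname{Hom}(i(\sigma'\chi),i(\sigma\chi))=\operatorname{Hom}(\sigma',\sigma).$$

Hence every irreducible subrepresentation of $i(\sigma\chi)$ has the form $i(\sigma'\chi)$ with $\sigma'$ generic. Such a representation is generic by Lemma 1. By Step 2, $V$ has a generic subquotient. Since $W$ is projective, $\operatorname{Hom}(W,V)\ne0$. ∎

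**Corollary 4.** *$\Phi$ is injective, and its cokernel is $\mathcal O$-torsion-free.*

*Proof.* Suppose that $\Phi(u)\in\mathfrak l\operatorname{End}_Z(\mathbf Z)$. Let $V$ be the image of $u$ in $P\otimes k$. By projectivity of $W$, we have $\operatorname{Hom}(W,V)=0$, and the same holds for the projection of $V$ to each $P_\lambda\otimes k$. Proposition 3 gives $V=0$. As $P$ is torsion-free, $u\in\mathfrak lE$.

Since $\operatorname{End}_Z(\mathbf Z)$ is torsion-free, this proves the second assertion. It also shows that $\ker\Phi$ is divisible. But $\bigcap_j\mathfrak l^jP=0$, so $\ker\Phi=0$. ∎

## 4. Proof of Theorem A

We regard $E$ as a subalgebra of $\operatorname{End}_Z(\mathbf Z)$. By Lemma 2, it suffices to prove $E=S$. Both are saturated $\mathcal O$-submodules: $E$ by Corollary 4, and $S$ because $\mathbf Z/\mathbf I$ is torsion-free. So it suffices to prove $E_L=S_L$.

Each component of $\mathfrak X_\lambda$ is a finite quotient of a torus, which parametrises unramified twists of the irreducible constituents. The preimage of $D_\lambda$ in this torus is a finite union of cosets of subtori of codimension one. Thus $D_\lambda$ has pure codimension one. It is stable under $\operatorname{Aut}(L/\operatorname{Frac}\mathcal O)$, so $(I_\lambda)_L$ is its full vanishing ideal.

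The same description shows that the non-general points of $D$ form a closed subset $T\subset\mathfrak X$ of codimension at least two. We compare $E_L$ and $S_L$ away from $T$.

Let $\epsilon\in E$ be the projection onto $P_{(n)}=W$. Then $E\epsilon=\mathbf Z$ and $\epsilon E\epsilon=Z$.

**Lemma 5.** *After localisation at a point $x\notin D$, both $E_L$ and $S_L$ equal $\operatorname{End}_{Z_L}(\mathbf Z_L)$.*

*Proof.* For $S_L$, this holds because each $D_\lambda$ lies over $D$.

By (K5), the only irreducible representation with parameter $x$ is generic. So $\epsilon$ kills no simple module of the localisation $E_x$, and $E_x\epsilon E_x=E_x$. Morita theory gives $E_x=\operatorname{End}_{\epsilon E_x\epsilon}(E_x\epsilon)$. ∎

**Lemma 6.** *$E_L$ and $S_L$ have the same completion at every general point $x\in D$.*

*Proof.* We use the notation of (K5). Let $(R,\mathfrak m)$ be the completed local ring of $\mathfrak X$ at $x$. The divisor $D$ is smooth at $x$; let $f\in R$ be a local equation for it.

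Let $Y$ be the set of points over $x$ in $\bigsqcup_\lambda\mathfrak X_\lambda$. Since $x$ is multiplicity free, the direct sum maps are étale at these points. So the completion of $\mathbf Z_L$ is $R^Y$, and the completions $\widehat E$ and $\widehat S$ are subalgebras of $\operatorname{Mat}_Y(R)$.

Let $Y_-\subset Y$ consist of the tuples in which $\alpha$ occurs in a strictly earlier entry than $\alpha\nu$. Its complement $Y_+$ is $Y\cap\bigsqcup D_\lambda$. The completion of $\mathbf I_L$ is therefore $(fR)^{Y_+}\oplus R^{Y_-}$. In blocks indexed by $Y_+$ and $Y_-$, this gives
$$\widehat S=\begin{pmatrix}R&fR\\R&R\end{pmatrix}.$$

*The shape of $\widehat E$.* The algebra $\widehat E$ contains all diagonal matrices, and in particular the diagonal idempotents $e_y$. It has exactly two simple right modules, $N_\pm=\operatorname{Hom}(P,\pi_\pm)$.

By (1), $\dim N_\pm e_y$ counts the generic constituents of $r_\lambda\pi_\pm$ with parameter $y$. By (K5) and the geometric lemma, the two counts add up to $1$, and the count for $\pi_-$ is $1$ exactly when $y\in Y_-$. So $e_y\widehat E$ is the projective cover of $N_\pm$ for $y\in Y_\pm$.

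Idempotents in the same class are thus equivalent, and the two diagonal blocks of $\widehat E$ are full matrix algebras over $R$. The column belonging to $\epsilon$ is also full, because $E\epsilon=\mathbf Z$, and it is indexed by a point of $Y_+$. Hence
$$\widehat E=\begin{pmatrix}R&\mathfrak a\\R&R\end{pmatrix}$$
for some ideal $\mathfrak a$. This ideal is proper, since there are two simple modules.

By (K6), the endomorphism ring $E_L$ of the finitely generated projective $P_L$ is a projective $Z_L$-module. So $\mathfrak a$ is free over $R$, hence principal. By Lemma 5 it contains a power of $f$. Therefore $\mathfrak a=f^cR$ with $c\ge1$.

*The exponent is one.* Suppose that $c\ge2$. Then $\mathfrak a\subset\mathfrak m^2$, so the lower right block makes $(R/\mathfrak m^2)^{Y_-}$ an $\widehat E$-module. All its composition factors are $N_-$, and its annihilator in $R$ is $\mathfrak m^2$. Let $N$ be the corresponding Hecke module in (K6).

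Choose a weight of $\pi_-$ in which $\alpha$ and $\alpha\nu$ occupy adjacent positions $i$ and $i+1$. The transposed weight does not occur in $\pi_-$, so it does not occur in $N$. The intertwiner
$$\iota=T_i(X_i-X_{i+1})+(Q-1)X_{i+1}$$
therefore kills the chosen generalised weight space of $N$. So does
$$\iota^2=(QX_i-X_{i+1})(QX_{i+1}-X_i).$$

As $x$ is multiplicity free, $R$ is also the completed local ring of the Laurent polynomial subalgebra at this weight. So $\iota^2$ defines an element $g\in R$. Since $Q^2\ne1$, at most one of its two factors vanishes at the weight, and $g\notin\mathfrak m^2$.

Let $g$ act centrally on $N$. The submodule $gN$ lacks the chosen weight, whereas every composition factor of $N$ has it. So $gN=0$, a contradiction. Thus $c=1$. ∎

The module $E_L$ is projective over the regular ring $Z_L$, and $T$ has codimension at least two. So an element of $\operatorname{End}_{Z_L}(\mathbf Z_L)$ that lies in $E_L$ away from $T$ lies in $E_L$.

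The same holds for $S_L$, because the part of $D_\lambda$ not lying over $T$ is dense in $D_\lambda$. Lemmas 5 and 6 now give $E_L=S_L$. Hence $E=S$, and $\operatorname{Hom}(P,-)$ is the equivalence of Theorem A. ∎

## 5. Proof of Theorem B

From now on $J=I'$. Let $K$ be the standard maximal compact subgroup of $G$, and let $K^1$ be the kernel of $K\to\mathrm{GL}_n(q)$. Choose the uniformiser $\varpi$ to correspond, under class field theory, to a lift of $\varphi^{-1}$. Then the scalar matrix $\varpi$ acts on an irreducible representation with parameter $\rho$ by $\det\rho(\varphi)^{-1}$.

By Clifford theory, each irreducible smooth $L$-representation of $\Gamma$ is an unramified twist of exactly one $\rho_o$. We apply (K6) with the $\rho_o$ as the $\alpha_j$. We need two more groups of standard facts.

**(K7) Depth zero.** The representation $\operatorname{c-Ind}_{K^1}^G\mathcal O$ is a progenerator of the depth-zero direct factor [V1, D2].

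The cuspidal representation $\rho_o$ has depth zero, and its $K^1$-invariants form Green's cuspidal representation $\sigma_o$ [BH2]. Its Hecke parameter is $Q_o=q^{|o|}$.

Let $\pi$ lie in the Bernstein block with multiplicities $m_o$. Then $\pi^{K^1}$ lies in the Harish-Chandra series of $\boxtimes_o\sigma_o^{\boxtimes m_o}$. It corresponds to the restriction of the Hecke module of $\pi$ to the finite Hecke algebra generated by the $T_i$ [Mo].

For a standard parabolic $MN$ and admissible $\pi$, the projection $\pi\to\pi_N$ induces an isomorphism $(\pi^{K^1})_{N(\mathbb F_q)}\cong(\pi_N)^{M\cap K^1}$ [MP, Proposition 6.7].

**(K8) Finite groups.** Let $\varepsilon,\bar\varepsilon\in\mathcal O\,\mathrm{GL}_n(q)$ be the averaging idempotents of the unipotent radicals of two opposite parabolics. For every module $V$, the maps $\varepsilon:\bar\varepsilon V\to\varepsilon V$ and $\bar\varepsilon:\varepsilon V\to\bar\varepsilon V$ are bijective [HL]. In particular, $\varepsilon\bar\varepsilon\varepsilon$ is invertible in $\varepsilon\mathcal O\,\mathrm{GL}_n(q)\varepsilon$.

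Alvis–Curtis duality $\mathbb D$ is self-adjoint. It sends the regular character to $|\mathrm{GL}_n(q)|_{p'}$ times the indicator function of the unipotent elements [DM]. Writing $\mu'$ for the transpose of $\mu$, we have
$$\mathbb D\chi_\mu=(-1)^{n-\sum_o|\mu(o)|}\chi_{\mu'},\qquad\frac{\chi_{\mu'}(1)}{\chi_\mu(1)}=\prod_o\prod_{(i,j)\in\mu(o)}Q_o^{\,j-i}.$$
The second identity follows from Green's hook formula [Mac, IV.6].

The quotient $H_m(Q)/(X_1-1)$ is the finite Hecke algebra, which is semisimple. For $\mu\in\mathcal P_n$, inflate the tensor product of the Specht modules $S^{\mu(o)}$ through these quotients. Let $\pi_\mu$ be the corresponding irreducible representation of $G$.

The $X_i$ act on Specht modules as Jucys–Murphy elements, so $\pi_\mu$ has parameter $\rho_\mu$. By (K7), $\pi_\mu^{K^1}$ has character $\chi_\mu$. The relation $X_1=1$ passes to the first factor of a parabolic subalgebra. Therefore:

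$(*)$ *As a representation of $G_{\lambda_1}$, the module $r_\lambda\pi_\mu$ is a direct sum of representations $\pi_\kappa$ with $\kappa\in\mathcal P_{\lambda_1}$.*

**Lemma 7.** *$\overline S$ is the quotient of $S$ by the annihilator of $\bigoplus_\mu\operatorname{Hom}(P,\pi_\mu)$. It is finite over $\mathcal O$.*

*Proof.* By (1) and $(*)$, the ideals $\mathfrak j_\lambda$ kill each $\operatorname{Hom}(P,\pi_\mu)$.

Conversely, suppose that they kill $\operatorname{Hom}(P,\pi)$, where $\pi$ is an $L$-representation in the Bernstein block with multiplicities $m_o$. Fix $o$ with $m_o>0$. Order the cuspidal support with the twists of $\rho_o$ first, and let $\lambda$ be the resulting composition.

On the corresponding cuspidal block of $M_\lambda$, the functor $V\mapsto V_\psi$ is faithful. The only unramified twist of $\rho_o$ in $\Sigma_{|o|}$ is $\rho_o$ itself. So on this component of $\mathfrak X_\lambda$, the ideal $(\mathfrak j_\lambda)_L$ is generated by $X_1-1$, where $X_1$ belongs to the factor $H_{m_o}(Q_o)$.

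By (K6), this $X_1$ acts as $1$ on the Hecke module of $\pi$. This holds for every $o$, so $\pi$ is a direct sum of representations $\pi_\mu$.

Thus $\overline S_L$ is semisimple, with simple modules $\operatorname{Hom}(P,\pi_\mu)$. The first assertion follows because $\overline S$ embeds in $\overline S_L$. The second holds because $S$ is finite over $Z$, and $Z$ takes integral values at the points $\rho_\mu$. ∎

**Lemma 8.** *Let $\theta_n$ be the image in $B_n(q)$ of $q^{-n(n-1)/2}\sum_{u\text{ unipotent}}u$. Then $\theta_n$ is a central unit, and the scalar matrix $\varpi$ acts on every $\pi_\mu^{K^1}$ as $\theta_n^{-1}$.*

*Proof.* Pairing $\chi_\mu$ with the dual of the regular character gives
$$\sum_{u\text{ unipotent}}\chi_\mu(u)=q^{n(n-1)/2}\,(\mathbb D\chi_\mu)(1).$$
So $\theta_n$ acts on $\chi_\mu$ by the scalar
$$\frac{(\mathbb D\chi_\mu)(1)}{\chi_\mu(1)}=\prod_o\prod_{(i,j)\in\mu(o)}(-1)^{|o|-1}q^{|o|(j-i)}=\det\rho_\mu(\varphi).$$
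These scalars are units of $\mathcal O$. Hence multiplication by $\theta_n$ on $B_n(q)$ has unit determinant, and both assertions follow. ∎

Let $\mathcal H$ be the $\mathcal O$-valued Hecke algebra of $(G,K^1)$. It contains $\mathcal O\,\mathrm{GL}_n(q)$.

**Proposition 9.** *The image of $\mathcal H$ in $\prod_\mu\operatorname{End}_L(\pi_\mu^{K^1})$ is $B_n(q)$.*

*Proof.* The image of $\mathcal O\,\mathrm{GL}_n(q)$ is $B_n(q)$. We must show that the image of $\mathcal H$ is no larger.

Let $e$ denote averaging over $K^1$. Put $t_a=\operatorname{diag}(\varpi1_a,1_{n-a})$ and $h_a=et_ae$. By the Cartan decomposition and the Iwahori factorisation of $K^1$, the algebra $\mathcal H$ is generated by $\mathcal O\,\mathrm{GL}_n(q)$ together with $h_1,\dots,h_{n-1}$ and $h_n^{\pm1}$. Lemma 8 deals with $h_n^{\pm1}$.

Let $a<n$. Let $N$ and $\bar N$ be the upper and lower unipotent radicals of type $(a,n-a)$. Let $\varepsilon$ and $\bar\varepsilon$ be the averaging idempotents of $N(\mathbb F_q)$ and $\bar N(\mathbb F_q)$.

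Take $v\in\pi_\mu^{K^1}$. The vector $t_av$ is fixed by $K\cap\bar N$ and by $K^1\cap M_{(a,n-a)}$. This has two consequences:

* $h_av$ lies in $\bar\varepsilon\pi_\mu^{K^1}$;
* $h_av$ is the average of $t_av$ over $K^1\cap N$, so it has the same image as $t_av$ in $(\pi_\mu)_N$.

By $(*)$ and Lemma 8, $t_a$ acts on the image of $v$ in this unnormalised Jacquet module as $q^{-a(n-a)/2}\theta_a^{-1}$. Here we view $\theta_a^{-1}\in B_a(q)$ inside $\mathcal O\,\mathrm{GL}_n(q)$. The last statement of (K7) gives
$$\varepsilon h_av=q^{-a(n-a)/2}\,\theta_a^{-1}\varepsilon v.$$
Since $\varepsilon$ is injective on $\bar\varepsilon\pi_\mu^{K^1}$, it follows that
$$h_av=q^{-a(n-a)/2}\,\bar\varepsilon\,(\varepsilon\bar\varepsilon\varepsilon)^{-1}\,\theta_a^{-1}\varepsilon\,v.$$
By (K8), the operator on the right lies in $\mathcal O\,\mathrm{GL}_n(q)$. It does not depend on $\mu$. ∎

*Proof of Theorem B.* Let $\mathcal C$ be the smallest full subcategory of smooth $\mathcal O[G]$-modules that contains the $\pi_\mu$ and is closed under direct sums and subquotients.

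Let $P'$ be a finitely generated progenerator of any direct factor containing the $\pi_\mu$. Let $A$ be the quotient of $\operatorname{End}(P')$ by the annihilator of $\bigoplus_\mu\operatorname{Hom}(P',\pi_\mu)$. This module is finite-dimensional over $L$, so $A$ embeds in a finite direct sum of copies of it. Hence $\operatorname{Hom}(P',-)$ identifies $\mathcal C$ with the category of right $A$-modules.

For $P'=P$, Lemma 7 shows that this is the category of right $\overline S$-modules. For $P'=\operatorname{c-Ind}_{K^1}^G\mathcal O$, Proposition 9 shows that it is the category of $B_n(q)$-modules. The two descriptions match $\operatorname{Hom}(P,\pi_\mu)$ with $\pi_\mu^{K^1}$. ∎

## 6. Proof of Theorem C

Let $\Pi=\tau^{\mathbb Z_\ell}\rtimes\varphi^{\widehat{\mathbb Z}}$ be the profinite completion of $\Gamma$. Call a point of $\mathfrak X_\lambda$ *integral* if all elements of $Z_\lambda$ take values at it that are integral over $\mathcal O$.

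**Lemma 10.** *The integral points of $\mathfrak X$ are the $n$-dimensional semisimple continuous representations of $\Pi$ over finite extensions of $\operatorname{Frac}\mathcal O$, taken up to isomorphism over $L$.*

*Proof.* Let $\rho$ be integral. Then $\rho(\tau)$ has finite order and $\rho(\varphi)$ has unit eigenvalues. So $\rho$ preserves a lattice over the ring of integers $\mathcal O'$ of a finite extension. Every element of $\mathrm{GL}_n(\mathcal O'/\ell^j)$ has finite order, because $k=\overline{\mathbb F}_\ell$. Thus $\rho$ has finite image modulo each $\ell^j$, and extends continuously to $\Pi$.

Conversely, let $\rho$ be a semisimple continuous representation of $\Pi$. By Clifford's theorem, $\rho(\tau)$ is semisimple. Its eigenvalues are permuted by $z\mapsto z^q$, so it has finite order. The restriction of $\rho$ to the dense subgroup $\Gamma$ is therefore smooth and semisimple, and it is integral because $\Pi$ is compact. ∎

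Since $Z$ is $\mathcal O$-flat and of finite type, every maximal ideal $\mathfrak m\subset Z$ containing $\mathfrak l$ is the reduction of an integral point. Two integral points have the same reduction exactly when their characteristic polynomials are congruent on $\Pi$.

Fix such an $\mathfrak m$, and let a hat now denote $\mathfrak m$-adic completion. For $Y\subset\mathfrak X_\lambda$, let $Y^{\mathfrak m}$ be the set of integral points of $Y$ whose direct sum reduces to $\mathfrak m$.

**Lemma 11.** *Let $Y\subset\mathfrak X_\lambda$ be closed and stable under $\operatorname{Aut}(L/\operatorname{Frac}\mathcal O)$. Let $A$ be the ring of restrictions to $Y$ of elements of $Z_\lambda$. Then evaluation identifies $\widehat A$ with the ring of those functions $Y^{\mathfrak m}\to L$ that agree on every finite subset with an element of $Z_\lambda$.*

*Proof.* The ring $A$ is reduced, $\mathcal O$-flat and of finite type, hence excellent. So $\widehat A$ is reduced and $\mathcal O$-flat.

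The ring $\widehat A$ is a finite product of quotients of power series rings over $\mathcal O$. Hence $\widehat A[1/\ell]$ is Jacobson, and its maximal ideals are the kernels of evaluation at points of $Y^{\mathfrak m}$. So evaluation is injective.

For a finite set $Y_0\subset Y^{\mathfrak m}$, the ring $A|_{Y_0}$ is finite over $\mathcal O$ and $\mathfrak m$-adically complete. It therefore equals $\widehat A|_{Y_0}$.

A function as in the statement thus determines a family of cosets of ideals of $\widehat A$, indexed by the sets $Y_0$, with the finite intersection property. A complete Noetherian semilocal ring is linearly compact, so these cosets have a common element. ∎

For a finite set $Y_0$ of integral points, $Z_\lambda|_{Y_0}$ is a finite $\mathcal O$-module, so it is closed under $\ell$-adic limits. It is therefore also the algebra generated by the coefficients of characteristic polynomials of *all* elements of $\Pi$.

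Apply Lemma 11 to $\mathfrak X_\lambda$, to $D_\lambda$, and to the locus $\rho_1\in\Sigma_{\lambda_1}$. Together with Lemma 10, it gives:

$(**)$ *The set of ideals $\mathfrak m$, the rings $\widehat Z_\lambda$, the maps $\widehat Z\to\widehat Z_\lambda$ and the ideals $\widehat I_\lambda$ are determined by the pair $(\Pi,\nu)$. The ideals $\widehat{\mathfrak j}_\lambda$ are determined by this pair and the representations $\rho_o$.*

Completion is flat, and $S$ is the kernel of $\operatorname{End}_Z(\mathbf Z)\to\operatorname{Hom}_Z(\mathbf I,\mathbf Z/\mathbf I)$. So
$$\widehat S=\{u\in\operatorname{End}_{\widehat Z}(\widehat{\mathbf Z}):u(\widehat{\mathbf I})\subset\widehat{\mathbf I}\}.\tag{2}$$

*Proof of Theorem C.* Choose fields $F$ and $F'$ with residue fields $\mathbb F_q$ and $\mathbb F_{q'}$. Primes denote objects attached to $F'$.

The map $a\mapsto q^a$ identifies $\overline{\langle q\rangle}$ with the additive group of a quotient ring of $\widehat{\mathbb Z}$. The topological generator $q'$ corresponds to a unit of this ring. Units lift to $\widehat{\mathbb Z}$, so $q'=q^a$ with $a\in\widehat{\mathbb Z}^\times$. Hence
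$$\Pi'\longrightarrow\Pi,\qquad\tau'\mapsto\tau,\quad\varphi'\mapsto\varphi^a$$
is an isomorphism, and it matches $\nu'$ with $\nu$.

The orbits $o$ are the same for $q$ and $q'$. In $\rho_o$ we have $\varphi^av_{z^{q'}}=v_z$, so the isomorphism also matches $\rho'_o$ with $\rho_o$.

By $(**)$ and (2), we obtain a bijection $\mathfrak m\leftrightarrow\mathfrak m'$ and isomorphisms of $\mathcal O$-algebras
$$\widehat S_{\mathfrak m}\cong\widehat S'_{\mathfrak m'}.\tag{3}$$
They match the ideals $\widehat{\mathfrak j}_\lambda$ and the central characters $\rho_\mu$.

*Part 2.* The algebra $S$ is finite over $Z$. So its category of $\ell$-power-torsion modules of finite length is the direct sum, over all $\mathfrak m\supset\mathfrak l$, of the categories of finite-length $\widehat S_{\mathfrak m}$-modules. Now apply Theorem A and (3).

*Part 1.* The algebra $\overline S$ is finite over $\mathcal O$, so it is the product of its $\mathfrak m$-adic completions. By flatness, the factor at $\mathfrak m$ is the largest torsion-free quotient of $\widehat S_{\mathfrak m}$ in which the $\widehat{\mathfrak j}_\lambda$ vanish. So (3) gives an isomorphism $\overline S\cong\overline S{}'$ that preserves the central characters $\rho_\mu$. Now apply Theorem B.

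*The converse.* Morita equivalence preserves the number $|\mathcal P_n|$ of irreducible characters. The series
$$\sum_n|\mathcal P_n|\,t^n=\prod_o\prod_{j\ge1}(1-t^{j|o|})^{-1}$$
determines the number of orbits of each size. It therefore determines $\sum_{|o|\text{ divides }i}|o|=\ell^{v_\ell(q^i-1)}$ for every $i$. By the description following the statement of Theorem C, these valuations determine $\overline{\langle q\rangle}$. ∎

## References

[BZ] I. N. Bernstein, A. V. Zelevinsky, *Induced representations of reductive $p$-adic groups I*, Ann. Sci. ÉNS 10 (1977).

[Be] R. Berry, *The derived $l$-modular unipotent block of $p$-adic $\mathrm{GL}_n$*, arXiv:2509.13088.

[BMO] C. Broto, J. Møller, B. Oliver, *Equivalences between fusion systems of finite groups of Lie type*, J. Amer. Math. Soc. 25 (2012).

[BM] M. Broué, J. Michel, *Blocs et séries de Lusztig dans un groupe réductif fini*, J. reine angew. Math. 395 (1989).

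[BDK] J. Brundan, R. Dipper, A. Kleshchev, *Quantum linear groups and representations of $\mathrm{GL}_n(\mathbb F_q)$*, Mem. Amer. Math. Soc. 149 (2001).

[BH1] C. Bushnell, G. Henniart, *Generalized Whittaker models and the Bernstein center*, Amer. J. Math. 125 (2003).

[BH2] C. Bushnell, G. Henniart, *Explicit functorial correspondences for level zero representations of $p$-adic linear groups*, J. Number Theory 131 (2011).

[BK] C. Bushnell, P. Kutzko, *The admissible dual of $\mathrm{GL}(N)$ via compact open subgroups*, Princeton, 1993; *Semisimple types in $\mathrm{GL}_n$*, Compositio Math. 119 (1999).

[CS] K. Y. Chan, G. Savin, *Iwahori component of the Gelfand–Graev representation*, Math. Z. 288 (2018).

[CR] J. Chuang, R. Rouquier, *Derived equivalences for symmetric groups and $\mathfrak{sl}_2$-categorification*, Ann. of Math. 167 (2008).

[D1] J.-F. Dat, *$\nu$-tempered representations of $p$-adic groups I*, Duke Math. J. 126 (2005).

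[D2] J.-F. Dat, *Finitude pour les représentations lisses de groupes $p$-adiques*, J. Inst. Math. Jussieu 8 (2009).

[D3] J.-F. Dat, *Equivalences of tame blocks for $p$-adic linear groups*, Math. Ann. 371 (2018).

[DM] F. Digne, J. Michel, *Representations of finite groups of Lie type*, Cambridge, 1991.

[DJ] R. Dipper, G. James, *The $q$-Schur algebra*, Proc. London Math. Soc. 59 (1989).

[Do] S. Donkin, *Invariants of several matrices*, Invent. Math. 110 (1992).

[DG] S. R. Doty, R. M. Green, *Presenting affine $q$-Schur algebras*, Math. Z. 256 (2007).

[Et] A. Eteve, *Generic unipotent representations of finite reductive groups*, arXiv:2611.16014.

[FS] L. Fargues, P. Scholze, *Geometrization of the local Langlands correspondence*, arXiv:2102.13459.

[GKV] V. Ginzburg, M. Kapranov, E. Vasserot, *Residue construction of Hecke algebras*, Adv. Math. 128 (1997).

[Ha] D. Hansen, *Beijing notes on the categorical local Langlands conjecture*, arXiv:2310.04533.

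[H1] D. Helm, *The Bernstein center of the category of smooth $W(k)[\mathrm{GL}_n(F)]$-modules*, Forum Math. Sigma 4 (2016).

[H2] D. Helm, *Whittaker models and the integral Bernstein center for $\mathrm{GL}_n$*, Duke Math. J. 165 (2016).

[HM] D. Helm, G. Moss, *Converse theorems and the local Langlands correspondence in families*, Invent. Math. 214 (2018).

[HL] R. Howlett, G. Lehrer, *On Harish-Chandra induction and restriction for modules of Levi subgroups*, J. Algebra 165 (1994).

[Mac] I. G. Macdonald, *Symmetric functions and Hall polynomials*, 2nd ed., Oxford, 1995.

[MS] V. Miemietz, C. Stroppel, *Affine quiver Schur algebras and $p$-adic $\mathrm{GL}_n$*, Selecta Math. 25 (2019).

[Mo] L. Morris, *Tamely ramified intertwining algebras*, Invent. Math. 114 (1993); *Level zero $G$-types*, Compositio Math. 118 (1999).

[MP] A. Moy, G. Prasad, *Jacquet functors and unrefined minimal $K$-types*, Comment. Math. Helv. 71 (1996).

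[Pu] L. Puig, *Algèbres de source de certains blocs des groupes de Chevalley*, Astérisque 181–182 (1990).

[Ro] R. Rouquier, *Modular representations of finite groups and Lie theory*, arXiv:2202.08451.

[Tu] W. Turner, *Equivalent blocks of finite general linear groups in non-describing characteristic*, J. Algebra 247 (2002).

[V1] M.-F. Vignéras, *Représentations $l$-modulaires d'un groupe réductif $p$-adique avec $l\ne p$*, Birkhäuser, 1996.

[V2] M.-F. Vignéras, *Schur algebras of reductive $p$-adic groups I*, Duke Math. J. 116 (2003).

[Ze] A. V. Zelevinsky, *Induced representations of reductive $p$-adic groups II*, Ann. Sci. ÉNS 13 (1980).

[Zh] X. Zhu, *Tame categorical local Langlands correspondence*, arXiv:2504.07482.
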